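\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{note}{Note}
\newtheorem*{qnA}{Question A}
\newtheorem*{qnB}{Question B}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\Sph{{\mathcal S}}\def\J{{\mathcal J}}\def\F{{\mathcal F}}\def\PP{{\mathcal P}}
\def\d{{\rm d}}\def\eps{\varepsilon}
\def\Im{\mathop{\rm Im}\nolimits}\def\Re{\mathop{\rm Re}\nolimits}
\DeclareMathOperator\SU{SU}\DeclareMathOperator\SO{SO}\DeclareMathOperator\U{U}
\DeclareMathOperator\II{II}\DeclareMathOperator\Id{Id}
\DeclareMathOperator\diag{diag}\DeclareMathOperator\Tr{Tr}

\begin{document}

\title{Every Closed Oriented 3-Manifold is a Summand of an Associative Submanifold of the 7-Sphere}
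\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Compact embedded associative 3-folds in the round 7-sphere are the links of Cayley cones with an isolated singularity. We prove that every closed oriented 3-manifold $M$ is a connected summand of such a link. More precisely, a connected sum of copies of $M$ and of $\Sph^1\times\Sph^2$ embeds in $\Sph^7$ as a special Legendrian submanifold, so the result holds already for special Lagrangian cones in $\C^4$. In particular, these cones can have links with arbitrary hyperbolic summands. We start from an almost special branched cover of a great sphere and cancel its phase with a dense array of Lawlor necks. We work modulo a 1-dimensional subgroup of $\SU(4)$, which supplies the parameters needed to remove all self-intersections and to close up.
\end{abstract}

\section{Introduction}

An oriented 3-fold in the round sphere $\Sph^7$ is \emph{associative} when the cone over it is a Cayley submanifold of $\R^8$, in the sense of Harvey and Lawson \cite{HL}. Such a cone is area-minimizing. If its link is compact and embedded, it is a local model for an isolated singularity of a Cayley 4-fold. The \emph{special Legendrian} 3-folds, which are the links of special Lagrangian cones in $\C^4$, form an important subclass.

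Lotay \cite{Lotay} classified the associative 3-folds in $\Sph^7$ which are group orbits or satisfy Chen's equality, building in the latter case on Fox's description \cite{Fox} of the ruled examples. He also observed that associative 3-folds are far more plentiful locally than these constructions suggest, so that the difficulty in finding new ones is global. Our aim is to show that compact associative 3-folds are very plentiful too.

\subsection{Motivation and summary}

The basic global problem is topological.

\begin{qnA}
Which 3-manifolds can appear in a compact associative 3-fold in $\Sph^7$?
\end{qnA}

Homogeneous and ruled examples, including the links of complex cones, are Seifert fibred. Haskins and Kapouleas constructed special Legendrian surfaces of every odd genus in $\Sph^5$ \cite{HK1}, and deduced that there are infinitely many topological types of special Legendrian 3-folds of the form $\Sph^1\times\Sigma$ \cite{HK3}. In \cite{HK2} they describe further examples, glued from necklaces of great spheres. More recently, Heller, Pedit and Ouyang \cite{HPO} found embedded special Legendrian surfaces of high genus, and Li and Zhang \cite{LZ} obtained embedded examples in higher dimensions from spiral products. For other nearly parallel ${\rm G}_2$ structures, Ball and Madnick \cite{BM1,BM2} found infinitely many topological types of ruled associative 3-folds. All these 3-folds are assembled from surfaces, circles and spheres, and we know of no earlier example in $\Sph^7$ with a hyperbolic piece.

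We show that there is no restriction at all on the pieces.

\begin{thm}\label{main}
Let $M$ be a closed, connected, oriented 3-manifold. There exist integers $d\geq1$, $k\geq0$ and a compact, connected, embedded special Legendrian, hence associative, submanifold $A\subseteq\Sph^7$ with an orientation-preserving diffeomorphism
$$A\cong(\#^dM)\,\#\,\big(\#^k(\Sph^1\times\Sph^2)\big).$$
\end{thm}

Since $A$ is embedded, the theorem also bears on the following question.

\begin{qnB}
How complicated can an isolated singularity of a special Lagrangian or Cayley 4-fold be?
\end{qnB}

For complex surfaces, the links of isolated singularities are graph manifolds. Theorem \ref{main} shows that nothing of this kind holds for general Cayley 4-folds.

\begin{cor}
Consider the links $A$ of special Lagrangian cones in $\C^4$ with an isolated singularity.
\begin{itemize}
\item[\emph{(a)}] Every closed oriented prime 3-manifold occurs in the prime decomposition of some $A$.
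\item[\emph{(b)}] The fundamental group of every closed oriented 3-manifold is a free factor of some $\pi_1(A)$.
\item[\emph{(c)}] There are $A$ with arbitrarily large simplicial volume. These admit no non-trivial circle action.
\end{itemize}
\end{cor}

\noindent For (c), take $M$ hyperbolic of large volume. Simplicial volume is additive under connected sum and vanishes in the presence of a circle action \cite{Gromov}.

\begin{note}
We have no control on $d$ and $k$, and we do not decide whether $M$ itself is a link. Our examples are Legendrian, so they are not new examples for the question in \cite{Lotay} about associative 3-folds which come from no other geometry.
\end{note}

The proof has four parts.

In $\S$\ref{legs} we immerse $M$ as a Legendrian with small positive phase, close to a branched cover of a great sphere. The model $\Re z^{3/2}$ at the branch locus is the one used by Donaldson \cite{D2} and He \cite{He}, but we need not solve any equation there.

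We want to cancel this phase by joining $M$ to many great spheres through Lawlor necks \cite{Lawlor}. Each neck exerts a force on its sphere, which has to be balanced. In $\S$\ref{twisted}--\ref{scaffolds} we pass to Legendrians twisted by a flat bundle with a 1-dimensional group $G\subseteq\SU(4)$, and show that any force can then be absorbed by a finite configuration of spheres.

In $\S$\ref{gluing} we carry out the gluing, with the number of necks tending to infinity. Gluing with finitely many Lawlor necks is developed in \cite{Bu1,J1,Lee}. The closest construction is that of Butscher \cite{Bu2}, who joined great spheres by Legendrian Lawlor necks. His examples are contact stationary but not minimal, because the height of a neck is accommodated by a Hopf rotation, which changes the phase. We use motions in $G$ instead. Removing an error by many small grafts, at the cost of extra topology, is an idea of Taubes \cite{Taubes}; see also Donaldson \cite{D1}. Our linear estimate rests on the screening effect of many small holes, known from \cite{CM,RT}.

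In $\S$\ref{embedded} we use the fact that $\Sph^7/G$ has dimension 6. We arrange that the solution has only transverse double points there, and resolve all of them with further necks. Finally we perturb the holonomy into a finite subgroup of $G$, in the spirit of the rational period conditions in \cite{HK1,HK3}.

\section{Special Legendrian submanifolds}\label{legs}

We begin with the local theory. We write $(\,,)$ for the Hermitian product on $\C^4$, $\langle\,,\rangle$ for its real part, and $\gamma=\langle iz,\d z\rangle$ for the contact form on $\Sph^7$.

\begin{dfn}
The \emph{phase} $\theta$ of an oriented Legendrian immersion $x:X^3\to\Sph^7$ is defined by $e^{i\theta}=\det_\C(x,e_1,e_2,e_3)$, for an oriented orthonormal frame $e_a$. We call $X$ \emph{special} if $\theta=0$. We put $L=\Delta+8$, where $\Delta=\mathop{\rm div}\nabla$. We let $\F\cong\SU(4)/\SO(3)$ be the 12-dimensional manifold of pairs $(p,\Pi)$, where $\Pi\subseteq T_p\Sph^7$ is a special Legendrian plane.
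\end{dfn}

Special Legendrians are associative, minimal and real analytic \cite[$\S$3]{Lotay}. It is convenient to have an explicit formula for nearby Legendrians. For $v\in TX$ define a symmetric endomorphism $B_v$ by $\langle B_va,b\rangle=\langle\II(a,b),iv\rangle$. This expression is totally symmetric in $a,b,v$.

\begin{lem}\label{graphlem}
Let $f$ be a function on $X$ with $(1+|\II|)|\nabla f|$ small, and let $v$ be the small solution of $v-\frac12B_vv=(1+|v|^2)\nabla f$. Then
\begin{equation}\label{xf}
x_f=e^{2if}(x+iv)/\sqrt{1+|v|^2}
\end{equation}
satisfies $x_f^*\gamma=0$. Wherever the determinant below is non-zero, $x_f$ is an immersion with phase
\begin{equation}\label{thetaf}
\theta_f=\theta+8f+\arg\det(\Id-B_v-v\otimes v+i\nabla v).
\end{equation}
The derivative of $f\mapsto\theta_f$ at $0$ is $L$. Its derivative at a solution of $\theta_f=0$ is the operator $L$ of the immersion $x_f$.
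\end{lem}

\begin{proof}
The derivative of $x+iv$ along $e_a$ is $e_a-B_ve_a+i\nabla_av-iv_ax$. Its real product with $i(x+iv)$ is $\langle B_vv-2v,e_a\rangle$, which gives $x_f^*\gamma=0$. Taking the determinant in the unitary frame $(x,e_1,e_2,e_3)$ gives \eqref{thetaf}, whose derivative at $0$ is $L$ because $B_v$ is real. A Legendrian variation $V$ is determined by $\gamma(V)$ up to a tangent field, and $\gamma(\partial_sx_{f+sh})=2h$ for every $f$. This proves the last claim.
\end{proof}

Near a point of $\Sph^7$ we use the chart
$$\C^3\times\R\ni(\zeta,u)\mapsto e^{iu}\big(\sqrt{1-|\zeta|^2},\zeta\big),$$
composed with an element of $\SU(4)$. Here $\gamma=\d u+\langle i\zeta,\d\zeta\rangle$. Given a special Lagrangian plane in $\C^3$, take special unitary coordinates $x+iy$ in which it is $\{y=0\}$. The \emph{graph} of a function $F(x)$ is the Legendrian
$$y=\nabla F,\qquad u=2F-x\cdot\nabla F.$$
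Its phase is a smooth function $\Theta(x,F,\nabla F,\nabla^2F)$, and
$$\Theta(0,0,0,H)=\Theta_0(H):=\Tr\arctan H.$$
A variation $h$ of $F$ has $\gamma(V)=2h$.

Two transverse special Lagrangian planes in $\C^3$ are $\SU(3)$-equivalent to $\R^3$ and $\diag(e^{i\phi_j})\R^3$, where $\phi_j\in(0,\pi)$ and $\sum\phi_j$ is $\pi$ or $2\pi$. Exchanging the planes exchanges the two cases. So there is exactly one way to label them $\Pi^+=\R^3$ and $\Pi^-=\diag(e^{i\phi_j})\R^3$ with $\sum\phi_j=\pi$. We call $\Pi^+$ the \emph{upper} and $\Pi^-$ the \emph{lower} plane.

\begin{ex}[Lawlor necks]\label{lawlor}
For $a_1,a_2,a_3>0$ put $D(s)=s^{-2}\big(\prod(1+a_js^2)-1\big)$ and
$$z_j(s)=\sqrt{a_j^{-1}+s^2}\,\exp\Big(i\int_{-\infty}^s\frac{a_j\,\d\sigma}{(1+a_j\sigma^2)\sqrt{D(\sigma)}}\Big).$$
Then $N=\{(z_j(s)x_j):s\in\R,\ x\in\Sph^2\}$ is an embedded special Lagrangian in $\C^3\setminus\{0\}$ asymptotic to a pair $\Pi^\pm$. Every pair occurs, and it determines the $a_j$ up to scale; see \cite{Lawlor} and \cite[$\S$2.2]{J2}. We call $\{s=0\}$ the \emph{waist}.

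Since $\langle i\zeta,\d\zeta\rangle|_N=\d s/\sqrt D$, the neck lifts to a Legendrian on which $u$ falls from $0$ at the upper end to $-\tau$ at the lower end, where $\tau=\int_\R\d s/\sqrt D$. The ends are the graphs of $E^+$ and $E^--\tau/2$. Expanding in $1/s$ gives
\begin{equation}\label{ends}
E^\pm=\mp\frac{t}{4\pi|x|}+O(|x|^{-2}),\qquad t=\frac{4\pi}{3\sqrt{a_1a_2a_3}},
\end{equation}
with the corresponding estimates for derivatives. We call $\tau$ the \emph{height} and $t$ the \emph{strength}. The dilation $(\zeta,u)\mapsto(\rho\zeta,\rho^2u)$ multiplies them by $\rho^2$ and $\rho^3$.

A bounded harmonic function on $N$ has limits $b^\pm$ at the two ends, which determine it. Its outward flux through these ends is $\pm\kappa(b^+-b^-)$, where the \emph{capacity} $\kappa>0$ depends continuously on $N$.
\end{ex}

We now show that every $M$ is nearly a solution.

\begin{prop}\label{almost}
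For every closed, connected, oriented 3-manifold $M$ and every small $\eps>0$ there is a Legendrian immersion $M\to\Sph^7$ with $\eps\leq\theta\leq3\eps$.
\end{prop}

\begin{proof}
Let $S_0=\R^4\cap\Sph^7$. By \cite{Hilden,Mont} there is an orientation-preserving 3-fold cover $\pi:M\to S_0$ branched over a knot, with local degree 2 along the ramification curve. Near this curve we may write $\pi(s,\xi)=(s,\xi^2)$, in Fermi coordinates $(s,z)$ for a suitable framing of the knot.

Let $F$ be a smooth function on $M$ equal to $\Re\xi^3$ near the curve. There $\d F=\Re(\frac32\xi\,\d z)$. So for $\delta>0$ the 1-jet of $f=\delta F$ extends to an immersion of $M$ into $\R\times TS_0$. The map $(f,\nabla f)\mapsto x_f$ of \eqref{xf} is a local diffeomorphism from $\R\times TS_0$ to $\Sph^7$ near the zero section. For small $\delta$ we thus obtain a Legendrian immersion of $M$.

Off the curve, the Hessian in the pulled back round metric is $\nabla^2F=H+O(1)$. Near the curve, $H$ is symmetric with eigenvalues $0,\pm\frac34|\xi|^{-1}$, and elsewhere we take $H=0$. We have $B=0$, and $|\nabla F|^2|\nabla^2F|$ is bounded. Hence the matrix in \eqref{thetaf} is $\Id+i\delta H+O(\delta)$. Now $\Id+i\delta H$ has positive determinant, and its inverse has norm at most 1. So the phase is $O(\delta)$ uniformly on $M$. Take $\delta\ll\eps$ and multiply the immersion by $e^{i\eps/2}$, which adds $2\eps$ to the phase.
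\end{proof}

\section{Twisted Legendrians}\label{twisted}

In this section we introduce the class of objects in which the construction takes place.

\begin{dfn}
Let $K=i\diag(1,1,-1,-1)$, with eigenspaces $\C^2_\pm$, and put
$$\U(1)=\{e^{sK}\},\qquad\mu=\tfrac12\gamma(K)=\tfrac12(|z_1|^2+|z_2|^2-|z_3|^2-|z_4|^2).$$
Let $T_m$ be the group of diagonal matrices in $\SU(4)$ of order dividing $m$. Here $m$ is a large odd integer, to be fixed in Proposition \ref{anchorprop}. Let $Q_8=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}\subseteq\SO(4)$ act by left multiplication on $\R^4=\mathbb H$. Its elements are signed permutation matrices; $\mathbf i$ commutes with $K$, while $\mathbf j$ and $\mathbf k$ anticommute with it. We define the compact group
$$G=\U(1)\cdot T_m\cdot Q_8\subseteq\SU(4).$$
\end{dfn}

\begin{lem}\label{grouplem}
Only finitely many elements of $G$ have an eigenvalue $\pm1$, and they commute with $K$. The points of $\Sph^7$ with non-trivial stabilizer form a finite union of spheres of dimension at most 3.
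\end{lem}

\begin{proof}
If $g$ anticommutes with $K$ then $g^2\in-T_m$. As $m$ is odd, $g^2$ does not have the eigenvalue 1. If $g$ commutes with $K$, the eigenvalues of $e^{sK}g$ are those of $g$ multiplied by $e^{\pm is}$. Finally, a non-trivial element of $\SU(4)$ fixes at most a complex 2-plane.
\end{proof}

\begin{dfn}
A \emph{twisted Legendrian} is a closed oriented 3-manifold $X$, possibly disconnected, with a flat principal $G$-bundle $P\to X$ and an equivariant map $\iota:P\to\Sph^7$ which is a Legendrian immersion on each horizontal leaf. A \emph{sheet} is a local horizontal section.

The metric, the phase, the operator $L$ and the construction in Lemma \ref{graphlem} all descend to $X$. If $X$ is special, we write $\J(X)$ for the kernel of $L$ on $X$, and call $X$ \emph{nondegenerate} if $\J(X)=0$.
\end{dfn}

An ordinary Legendrian is a twisted Legendrian with trivial bundle. We need two other examples.

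\begin{ex}[Spheres]
From now on a \emph{sphere} is an $\SU(4)$-translate $S$ of $S_0$. Spheres form the 9-manifold $\PP=\SU(4)/\SO(4)$. We regard $S$ as the twisted Legendrian $S/\{\pm1\}$, with $P=G\times_{\pm1}S$. Then $\J(S)$ is the 9-dimensional space of trace-free quadratic forms.
\end{ex}

\begin{ex}[The anchor]
The \emph{anchor} is $S_0/Q_8$, with $P=G\times_{Q_8}S_0$. It is nondegenerate, since $Q_8$ acts irreducibly on $\R^4$. Note that $Q_8$ is the whole stabilizer of $S_0$ in $G$. Indeed, a real element $g\in\U(1)\cdot T_m$ satisfies $g=g^m\in\U(1)$, so $g=\pm1$.
\end{ex}

The advantage of twisting is that nondegenerate solutions come in families.

\begin{lem}\label{reglue}
Let $X$ be special and nondegenerate. Let $\Sigma_1,\ldots,\Sigma_l\subseteq X$ be disjoint embedded 2-spheres, each with a chosen side and a chosen sheet over it. For small $\sigma\in\R^l$, cut $P$ along each $\Sigma_j$ and reglue by $e^{\sigma_jK}$. Then these bundles carry a smooth family $X(\sigma)$ of nondegenerate special twisted Legendrians with $X(0)=X$. The derivative at $0$ in the direction $\sigma$ is given by a function $h$ which solves $Lh=0$ off the $\Sigma_j$, and which becomes smooth across $\Sigma_j$ on subtracting $\sigma_j\mu$ on the chosen side.
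\end{lem}

\begin{proof}
Near $\Sigma_j$, the translate of the sheet by $e^{\sigma_jK}$ is, up to reparametrization, of the form \eqref{xf} with $f=\sigma_j\mu+O(\sigma_j^2)$. Using this $f$ on the chosen side, and cutting it off away from $\Sigma_j$, gives a twisted Legendrian with the reglued bundle. As $L$ is invertible, the implicit function theorem corrects its phase to zero.
\end{proof}

\subsection{Self-intersections}

\begin{dfn}
Let $X$ be a special twisted Legendrian.
\begin{itemize}
\item[(a)] A point of $X$ is \emph{plain} if, for $p\in P$ above it, $\iota$ is an immersion at $p$ and $\iota^{-1}(\iota(p))=\{p\}$. This is an open condition, and it forces $\iota(p)$ to have trivial stabilizer. We call $X$ \emph{simple} if plain points are dense.
\item[(b)] A \emph{crossing} $e$ is a $G$-orbit of pairs $p^\pm\in P$, lying over distinct points $x_e^\pm\in X$, such that $\iota(p^+)=\iota(p^-)$ and the two branches of $\iota$ are transverse. Transversality means that $\mu\neq0$ and that the two Legendrian planes are transverse in $\ker\gamma$. We choose the labels so that $p^+$ carries the upper plane. We call $x_e^\pm$ the \emph{nodes} and put
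$$\ell_e(f)=f(x_e^+)-f(x_e^-).$$
The crossing is \emph{clean} if $\iota(p^\pm)$ has no other preimage.
\end{itemize}
\end{dfn}

Crossings persist under $C^1$-small perturbations. Distinct clean crossings have distinct nodes.

\begin{lem}\label{simplelem}
Let $X$ be a special twisted Legendrian.
\begin{itemize}
\item[\emph{(a)}] Suppose $\mu$ does not vanish identically on any leaf. If $X$ is not simple, then two disjoint open subsets of leaves have the same image.
\item[\emph{(b)}] If $X$ is connected and has a plain point, then $X$ is simple.
\end{itemize}
\end{lem}

\begin{proof}
(a) By analyticity the set $\{\mu\neq0\}$ is dense in $P$, and $\iota$ is an immersion on it. Suppose it contains an open set of non-plain points. Cover the pairs of distinct points of $\{\mu\neq0\}$ by countably many products of disjoint closed embedded balls. Baire's theorem gives a diffeomorphism $\psi$ between two disjoint open subsets of $P$ with $\iota\psi=\iota$. It preserves the leaves, as these are tangent to $\ker\iota^*\gamma$.

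(b) If $\mu$ vanished on a leaf then $K$ would be tangent to it, and no point would be plain. So (a) applies. Suppose $X$ is not simple. Then $\psi$ restricts to a local isometry of leaves. A local isometry of complete, simply connected analytic manifolds extends globally \cite[VI.6]{KN}. We obtain two local isometries from the universal cover of a leaf onto leaves of $P$, and by analyticity they have the same composition with $\iota$. They are distinct, so they differ on a dense set. Hence no point is plain, a contradiction.
\end{proof}

The anchor is simple by (a), because its leaves embed as distinct spheres. Below, \emph{generic} means in a residual set.

\begin{lem}\label{genericlem}
Let $X$ be simple and let $S$ be a generic sphere. Then every non-plain point of $X\sqcup S$ is either a non-plain point of $X$ whose image misses $G\cdot S$, or a node of one of finitely many clean crossings. In particular, $X\sqcup S$ is simple.
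\end{lem}

\begin{proof}
The spheres through one, two or three given $\R$-independent points form a set of dimension at most 5, 2 or 0 respectively. Any two points $x,y$ of a sphere satisfy $\Im(x,y)=0$. A type of configuration is absent from a generic $S$ if the pairs consisting of a sphere and such a configuration form a set of dimension at most 8.

\emph{Single points.} By Lemma \ref{grouplem}, a generic $S$ has no point with non-trivial stabilizer, since $3+5=8$. Also $K$ is nowhere tangent to $S$. Tangency at $x$ requires $\mu(x)=0$ and $x,Kx\in S$, which gives dimension $6+2$.

\emph{Pairs.} Let $I=\{(x,g)\in\Sph^7\times G:\Im(x,gx)=0,\ gx\neq\pm x\}$. The function $\Im(x,gx)$ vanishes for all $x$ only if $g^2=1$, so $\dim I\leq7$ by Lemma \ref{grouplem}. Hence a generic $S$ has only finitely many $(x,g)\in I$ with $x,gx\in S$. For these, $S\cap g^{-1}S$ contains no circle, so the Legendrian planes are transverse. For the same reason $g$ satisfies no real quadratic equation, as otherwise it would preserve the real span of $x$ and $gx$. In particular $g\notin\U(1)$.

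To get $\mu(x)\neq0$, it suffices to show that for $g\notin\U(1)$ the analytic function $\Im(x,e^{sK}gx)$ does not vanish identically on the connected manifold $\{\mu=0\}\times\R$. Suppose it does. Write $x=x_++x_-$ with $x_\pm\in\C^2_\pm$, so $\mu=0$ means $|x_+|=|x_-|$. If $g$ commutes with $K$, then $(x_+,gx_+)$ and $(x_-,gx_-)$ are conjugate for all such $x$, and so $g\in\U(1)$. If $g$ anticommutes with $K$, then $\Im(x,gx)$ is real bilinear in $x_+,x_-$. It therefore vanishes for all $x$, so $g^2=1$, contrary to Lemma \ref{grouplem}.

\emph{Triples.} Suppose $x,gx,g'x\in S$ are pairwise independent. If all three are independent then they determine $S$, and $\dim(I\times G)\leq8$. Otherwise $x$ lies in $W=\ker(g'-a-bg)$ for some non-zero real $a,b$. We show that the possible $(g,g',a,b,x)$ form a set of dimension at most 6.

Given $g,g',b$ there are finitely many $a$ with $W\neq0$. So the case $\dim_\C W\leq2$ contributes at most $3+3$. In general, since $g'$ is unitary,
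$$\Re(y,gy)=c|y|^2\ \text{ on }W,\qquad\text{where }a^2+b^2+2abc=1.$$
If $W=\C^4$ then $g+g^{-1}=2c$, which we have excluded. Let $\dim_\C W=3$. Any two hyperplanes meet and $\U(1)$ acts freely, so $g$ determines $c$, and $(g,a,b)$ determines $g'$ up to finitely many choices. Thus $(g,g',a,b)$ has at most 2 parameters. It remains to see that $\Im(y,gy)$ does not vanish identically on $W$, for then $x$ has at most 4. If it did vanish, the orthogonal projection of $gy$ to $W$ would be $cy$ for all $y\in W$. Taking $0\neq y\in W\cap g^{-1}W$ gives $c=\pm1$. Then $gx=\pm x$, which is false.

\emph{Intersections with $X$.} The 9-manifold $\{(S,p):\iota(p)\in S\}$ fibres over $P$, and its projection to $\PP$ is a local diffeomorphism exactly where $S$ is transverse to $\iota$. So a generic $S$ is transverse to $\iota$, and avoids the closed nowhere dense set of non-plain points. Finally, the $(S,x,g)$ with $x\in\iota(P)$, $gx\neq\pm x$ and $x,gx\in S$ form a set of dimension at most $4+1+2$.
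\end{proof}

\section{Scaffolds}\label{scaffolds}

A neck of strength $t>0$ at a crossing $e$ will contribute $t\ell_e$ to the obstruction to gluing. In this section we build configurations on which these contributions can cancel any given one.

We say that finitely many functionals on a finite-dimensional space \emph{positively span} if there is no non-zero vector on which they are all non-negative. This is an open condition. It implies that every functional is a combination of them with strictly positive coefficients.

\begin{dfn}
A \emph{base} is a connected, simple, nondegenerate special twisted Legendrian $X$ for which there is a sphere $S_*$ with finitely many crossings with $X$ whose functionals positively span $\J(S_*)^*$.

A \emph{scaffold} over $X$ is a disjoint union $Z$ of $X$ and finitely many spheres, with a finite set $\mathcal E$ of crossings between distinct components. We require that these crossings connect $Z$, and that the $\ell_e$, $e\in\mathcal E$, positively span $\J(Z)^*$.
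\end{dfn}

A union of scaffolds over $X$ is a scaffold over $X$. The spheres of a scaffold may be moved slightly and independently. By Lemma \ref{genericlem}, applied to one sphere at a time, we can thus make all its crossings clean.

We shall use the following observation. Let $H$ be a real symmetric trace-free $4\times4$ matrix with kernel $\R x$. For small $\eta>0$, the spheres $S_0$ and $e^{i\eta H}S_0$ meet at $x$, and the angles $\phi_j$ are $\eta$ times the non-zero eigenvalues of $H$, modulo $\pi$. So the sign of $\det(H|_{x^\perp})$ decides which sphere is upper.

\begin{prop}\label{anchorprop}
If the odd integer $m$ is large enough, the anchor is a base.
\end{prop}

\begin{proof}
Let $J$ be the $4\times4$ matrix with all entries 1, and let
$$\Sigma=\Big\{x\in(\R\setminus\{0\})^4:\Big(\sum x_j\Big)\Big(\sum x_j^{-1}\Big)=4\Big\}.$$
For $x\in\Sigma$ put $d_j=(\sum_lx_l)/x_j$. Then $H_x=J-\diag(d_j)$ is trace-free with kernel $\R x$. Let $\Sigma'\subseteq\Sigma$ be the subset where $\mu\neq0$ and exactly one $d_j$ is negative. By eigenvalue interlacing, $H_x$ has one positive and two negative eigenvalues for all $x\in\Sigma'$.

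For $\sigma\neq0,\pm1$, the point $(1,1,\sigma,-\sigma)$ and its permutations lie in $\Sigma$ and have exactly one negative $d_j$. At these points the normal $(2-2x_j^{-2})$ to $\Sigma$ is non-zero with two zero entries, whereas $\d\mu$ has no zero entry. So they lie in the closure of $\Sigma'$.

Suppose that a trace-free quadratic form $q$ is non-negative on $\Sigma'$. It is then non-negative on the plane spanned by $(1,1,0,0)$ and $(0,0,1,-1)$, and on all its images under permutations. One of these images is the orthogonal complement. As $q$ is trace-free, it vanishes on all these planes. They contain all sums and differences of two coordinate vectors, so $q=0$. By compactness, the evaluations at finitely many unit vectors $x\in\Sigma'$ positively span.

Let $S_*=e^{i\eta(J-\Id)}S_0$ with $\eta>0$ small. For $D$ real, diagonal and trace-free, $S_*$ meets $e^{i\eta D}S_0$ at the points corresponding to the kernel of
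$$\eta^{-1}\Im\big(e^{-i\eta D}e^{i\eta(J-\Id)}\big)=J-\Id-D+O(\eta).$$
Take one of our points $x$. At $\eta=0$ and $D=\diag(d_j-1)$ the determinant of this matrix vanishes. Its derivative in the direction $\diag(1,1,-1,-1)$ of $D$ is a non-zero multiple of $\mu(x)$. So for small $\eta$ we can adjust $D$ to obtain an intersection point close to $x$, where $\mu\neq0$. The angles there are $\eta$ times the non-zero eigenvalues of $H_x$, up to $O(\eta^2)$. Hence the planes are transverse, and they are ordered in the same way for all our points $x$.

Fix such an $\eta$. Each intersection is a transverse intersection of $S_*$ with $\U(1)e^{i\eta D}S_0$. It therefore survives when $e^{i\eta D}$ is replaced by a nearby element of $T_m$, and such elements exist for large $m$.
\end{proof}

We fix this $m$ for the rest of the paper. Once one sphere can be held in place, almost all can.

\begin{prop}\label{allspheres}
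Let $X$ be a base. Every sphere which is not $\U(1)$-invariant belongs to a scaffold over $X$.
\end{prop}

\begin{proof}
The invariant spheres are the zeros of a non-trivial Killing field on $\PP$, so their complement $\PP^*$ is connected. On a sphere in $\PP^*$, the set $\{\mu\neq0\}$ is dense. The set $\mathcal U\subseteq\PP^*$ of spheres which belong to scaffolds is open and contains $S_*$. If $\mathcal U\neq\PP^*$, there is a small open geodesic ball in $\mathcal U$ with a boundary point $S\in\PP^*\setminus\mathcal U$. Use special unitary coordinates in which $S=S_0$. There is then a non-zero trace-free symmetric matrix $\nu$ such that, whenever $\Tr(\nu H)>0$, we have $e^{i\eta H}S\in\mathcal U$ for small $\eta>0$.

For $x$ in a dense open subset of $S$, we have $\mu(x)\neq0$ and the quadratic form $\nu|_{x^\perp}$ is not a multiple of the metric. Then $\Tr(\nu H)>0$ defines an open half-space in the trace-free symmetric endomorphisms of $x^\perp$. In a basis diagonalizing $\nu|_{x^\perp}$, its boundary contains all matrices with zero diagonal, among which the determinant takes both signs. So the determinant takes both signs in the half-space too. Thus $S$ crosses spheres of $\mathcal U$ at $x$ both as the upper and as the lower sheet.

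Do this at nine points whose evaluations form a basis of $\J(S)^*$. Adjoin $S$ and these 18 crossings to a union of scaffolds containing the 18 spheres. If $f\in\J$ has $\ell_e(f)\geq0$ for all $e$, then $f$ vanishes off $S$, hence at the nine points, hence on $S$. So $S\in\mathcal U$, a contradiction.
\end{proof}

\begin{cor}\label{portcor}
Let $X$ be a base and $(p,\Pi)\in\F$. There is a scaffold over $X$, with clean crossings, containing a sphere $S\ni p$ such that $T_pS$ is transverse to $\Pi$, the plane $\Pi$ is upper, and $p\in S$ is not a node.
\end{cor}

\begin{proof}
The conditions on $T_pS$ define a non-empty open subset of the 5-dimensional family of spheres through $p$. We claim that a generic member has $gS\neq S$ for all $g\neq\pm1$. The spheres containing $p$ and some $gp\neq\pm p$ form a set of dimension at most 3. There are finitely many $g\neq\pm1$ with $gp=\pm p$, and each acts non-trivially on the family $\SU(3)/\SO(3)$. This proves the claim. We may also assume that $S$ is not the image of a leaf of $X$. Then $X\sqcup S$ is simple, by Lemma \ref{simplelem}(a) and analyticity.

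Choose 18 spheres crossing $S$ in both orders at nine points, as above, and include them in scaffolds by Proposition \ref{allspheres}. Finally, perturb all spheres except $S$ using Lemma \ref{genericlem}, so that they also miss the orbit $G\cdot p$.
\end{proof}

\section{The gluing theorem}\label{gluing}

We now state the balancing condition and show that it suffices for gluing.

\begin{dfn}
A \emph{cluster} is a special twisted Legendrian $Z$ with a finite set $\mathcal E$ of crossings and weights $t_e>0$. We require that the nodes are distinct, that the $\ell_e$ span $\J(Z)^*$, and that $\sum t_e\ell_e=0$ on $\J(Z)$. In a \emph{cluster with a port} there is a further point $o\in Z$, not a node, with a weight $t_o>0$, and the last condition is replaced by
\begin{equation}\label{balance}
\sum_{e\in\mathcal E}t_e\ell_e(q)=t_o\,q(o)\qquad\text{for all }q\in\J(Z).
\end{equation}
\end{dfn}

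A scaffold with distinct nodes can always be weighted so as to be a cluster, with or without a prescribed port.

We treat two settings together. In each we consider a sequence of data with neck scale $\rho\to0$, and suppress the index. All constants are uniform along the sequence.

\medskip\noindent\textbf{Setting I.} We have one fixed cluster $Z$, without a port.

\medskip\noindent\textbf{Setting II.} Let $\eps\to0$, and immerse $M$ as in Proposition \ref{almost}, with phase $\theta_M$. Put
$$\rho=\eps^{1/3}r,\qquad\lambda=\eps^{-1/6}r,\qquad\text{so that}\quad\lambda^{-2}=\rho r^{-3}=\eps\rho^{-2}.$$
Here $r$ is chosen after the immersion, and is so small that $\lambda\leq\eps$ and $\lambda^{j+1}|\nabla^j\II|\leq\eps$ for $j\leq3$. Thus $M$ is asymptotically flat at scale $\lambda$, and $\rho\ll r\ll\lambda$.

Take a maximal $r$-separated set $\{p_i\}\subseteq M$, with Voronoi cells $V_i$, and put
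$$t_i=\rho^{-3}\int_{V_i}\theta_M.$$
The $t_i$ lie in a fixed compact subset of $(0,\infty)$. Choose a special Legendrian plane $\Pi_i$ within $O(\eps)$ of $T_{p_i}M$.

Apply Corollary \ref{portcor} to the anchor. By compactness of $\F$, finitely many scaffolds serve for all $(p,\Pi)$, if the sphere $S$ in each is allowed to move in a small compact set. So for each $i$ we obtain a cluster $Z_i$, with its own copy of the anchor, and with a port of weight $t_i$ at $p_i$, at which $\Pi_i$ is the upper plane. These clusters, together with their weights, nodes and angles, can be taken in a compact family of clusters.

\subsection{The approximate solution}

Each crossing in a cluster, and each port, determines planes $\Pi^\pm$ and a weight $t$. Take the Lawlor neck for $\Pi^\pm$ of strength $\rho^3t$. Its height $\tau$ is comparable to $\rho^2$. We first separate the two sheets by this height along a Hopf circle.

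At a port, we move $S$ by $O(\rho^2)$ so that the port lies at $e^{-i\tau}p_i$. We adjust the weights $t_e$ slightly to retain \eqref{balance}.

At a crossing, we replace the lower sheet by its translate under $e^{sK}$, which is again a sheet. The projections of the two sheets to $\mathbb{CP}^3$ are transverse. So there is a unique nearby pair of points $p(s)$ and $e^{-i\tau(s)}p(s)$ on the upper and lower sheet. Differentiating and applying $\gamma$ gives $\tau'(0)=-2\mu\neq0$. Hence some $s=O(\rho^2)$ produces the required height.

In a chart centred at the upper point, the two sheets are now graphs over $\Pi^\pm$ of functions $F^\pm$ with
$$F^+(0)=0,\qquad F^-(0)=-\tau/2,\qquad\nabla F^\pm(0)=0.$$
We have $\nabla^2F^\pm=O(\rho^2+|x|)$ on a cluster, and $\nabla^2F^+=O(\eps)$ for $|x|\leq r$ on $M$.

Let $\chi$ be a cut-off function equal to 1 on $[0,\frac12]$ and 0 on $[1,\infty)$. Let $R$ be a large constant. Let $r_*$ be $r/4$ on $M$, and a small constant on the clusters. On $|x|\leq R\rho$ we replace the two sheets by the Legendrian Lawlor neck. On $R\rho\leq|x|\leq r_*$ we replace them by the graphs of
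$$F^\pm-\chi\Big(\frac{|x|}{2R\rho}\Big)\big(F^\pm-F^\pm(0)\big)+\chi\Big(\frac{|x|}{r_*}\Big)E^\pm.$$
Joining the flat bundles by means of the chosen sheets, we obtain a twisted Legendrian $X_\rho$. We write $\theta$ and $L$ for its phase and operator, and $L_0$ for the operator before gluing. The waists divide $X_\rho$ into parts belonging to $M$ and to the clusters.

Let $w$ be a smooth weight comparable to $\min(1,\rho+\text{distance to the waists})$. Then $w\leq Cr$ on $M$, and $X_\rho$ has uniformly bounded geometry at scale $w$. Let $|\cdot|_{j,\alpha}$ be the supremum of the $C^{j,\alpha}$ norms on balls of radius a small multiple of $w$, rescaled to unit size. We put
$$\|f\|=\rho^{-2}|f|_{2,\alpha},\qquad\|g\|'=\rho^{-4}|w^4g|_{0,\alpha}.$$
For a function $h$ on $X_\rho$, let $\hat h$ be its product with $1-\chi(|x|/4R\rho)$ near each neck. Using the coordinate $x$, we regard $\hat h$ as a function on the unglued manifold, vanishing near the nodes, the ports and the $p_i$.

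\begin{lem}\label{errorlem}
The phase of $X_\rho$ has the following properties.
\begin{itemize}
\item[\emph{(a)}] $\theta=O(\rho^3w^{-2})$ on the clusters and $\theta=O(\eps)$ on $M$, in the rescaled H\"older norms. In particular $\rho^{-2}|w^2\theta|_{0,\alpha}\to0$.
\item[\emph{(b)}] $\rho^{-3}\int_Zq\hat\theta\to0$, uniformly over the clusters $Z$ and over bounded $q\in\J(Z)$.
\item[\emph{(c)}] $\rho^{-3}\int_{V_i}\hat\theta\to0$, uniformly in $i$.
\end{itemize}
\end{lem}

\begin{proof}
The Lawlor neck has phase zero in $\C^3$. So on $|x|\leq2R\rho$ we have $\theta=O(\rho)$ on a cluster, and $\theta=O(\eps)$ on $M$. For $2R\rho\leq|x|\leq r_*$, write $E=\chi(|x|/r_*)E^\pm$, so that $\nabla^jE=O(\rho^3|x|^{-1-j})$. Since $\Theta$ is smooth, adding $E$ to $F^\pm$ changes the phase by
\begin{equation}\label{change}
\Theta_0(\nabla^2E)+O\big((|x|+|\nabla^2F^\pm|)|\nabla^2E|+|\nabla E|+|E|\big).
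\end{equation}
The error term is $O(\rho^3|x|^{-2})$ on a cluster, and $O(\rho^3|x|^{-2}+\eps\rho^3|x|^{-3})$ on $M$. The first term vanishes for $|x|\leq r_*/2$. Elsewhere it is the Euclidean Laplacian of $E$, which is $O(\rho^3r_*^{-3})$, plus $O(\rho^6r_*^{-6})$. This proves (a), as $\eps r^2\rho^{-2}=\eps^{1/3}$.

On $M$, by \eqref{ends} and the divergence theorem, the first term in \eqref{change} has integral $-\rho^3(t_i+o(1))$. This cancels $\int_{V_i}\theta_M$. The error term has integral $O(\rho^3r+\rho^3\eps|\log\eps|)$, and the region $|x|\leq4R\rho$ contributes $O(\eps\rho^3)$. This proves (c).

For (b), we may assume that the clusters converge. On the limit, let $Y$ be the sum of the functions $\mp t\,\chi(|x|/r_*)/4\pi|x|$ over the nodes and the port. By (a) and dominated convergence, $\rho^{-3}\hat\theta$ tends in $L^1$ to the distribution
$$L_0Y-\sum t_e(\delta_{x_e^+}-\delta_{x_e^-})+t_o\delta_o,$$
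with the last term omitted in Setting I. By the balancing condition this annihilates $\J(Z)$.
\end{proof}

\subsection{The linear estimate}

The next proposition controls $L^{-1}$ and $L^{-1}\theta$ at the same time.

\begin{prop}\label{key}
Suppose that $\sup|h|$ is bounded and $\rho^2Lh=g+c\,\theta$, where $\|g\|'\to0$ and the constants $c$ are bounded. Then $\sup|h|\to0$.
\end{prop}

\begin{proof}
We pass to subsequences freely. By Lemma \ref{errorlem}(a) we have $|w^2Lh|_{0,\alpha}\to0$, so Schauder estimates bound $|h|_{2,\alpha}$.

\emph{Step 1: the necks.} Where $|x|\geq2R\rho$, the glued and unglued metrics differ by $O(\rho^3w^{-3})$ in the rescaled norms. Hence
\begin{equation}\label{keq}
L_0\hat h=c\rho^{-2}\hat\theta+k,\qquad|k|\leq C\rho^2w^{-4}.
\end{equation}
Along any sequence of necks, rescaled by $\rho^{-1}$, the function $h$ subconverges to a bounded harmonic function on a Lawlor neck. Let $b^\pm$ be its limits and $\kappa$ the capacity. For fixed large $a$, the integral of $k$ over $|x|\leq a\rho$ is the flux of $h$ through $|x|=a\rho$, up to $o(\rho)$. The integral of $|k|$ over $a\rho\leq|x|\leq r_*$ is $O(\rho/a)$. So, on the upper and lower sheet respectively,
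\begin{equation}\label{mass}
\rho^{-1}k\ \text{ concentrates at $x=0$ with mass }\ \pm\kappa(b^+-b^-).
\end{equation}

\emph{Step 2: the clusters.} Take a convergent sequence of clusters, with limit $Z$. Away from the nodes and the port, $\hat h$ converges to a bounded solution of $L_0q=0$. The singularities are removable, so $q\in\J(Z)$.

On a small fixed ball about a node or port, write $\hat h$ as a solution of the homogeneous equation plus the Green's potential of the right side of \eqref{keq}. The potential of $k$ is $O(\rho/w)$, and that of $\rho^{-2}\hat\theta$ is $O(\rho|\log\rho|)$. Therefore
\begin{equation}\label{clusterconv}
|\hat h-q|\leq C\rho/w+o(1)
\end{equation}
on the whole cluster. In particular, the limits $b^\pm$ at ends lying in $Z$ are the values of $q$.

Now integrate \eqref{keq} against $\rho^{-1}q'$, with $q'$ in the kernel of $L_0$. These kernels converge to $\J(Z)$, since in Setting II the clusters consist of spheres and anchors. By \eqref{mass} and Lemma \ref{errorlem}(b),
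\begin{equation}\label{stiff}
\sum_{e\in\mathcal E}\kappa_e\ell_e(q)\ell_e(q')=\kappa_o\big(b-q(o)\big)q'(o)\qquad\text{for all }q'\in\J(Z).
\end{equation}
Here $b$ is the limit at the $M$ end of the neck at the port. The left side is a positive definite form on $\J(Z)$, because the $\ell_e$ span. In Setting I the right side is absent, so $q=0$.

In Setting II, let $\beta\geq0$ be the squared norm of evaluation at $o$ with respect to this form. Then \eqref{stiff} gives $q(o)=\beta\kappa_o(b-q(o))$, and so
\begin{equation}\label{effective}
\kappa_o\big(b-q(o)\big)=\kappa'b,\qquad\kappa'=\frac{\kappa_o}{1+\beta\kappa_o}.
\end{equation}
The same formula defines a number $\kappa_i'$ for each cluster $Z_i$. By compactness these numbers are bounded above and away from zero. Note also that $q=0$ if $b=0$.

\emph{Step 3: the manifold $M$.} Choose any sequence of base points in $M$ and rescale by $\lambda^{-1}$, so that $M$ converges to $\R^3$. Before rescaling, \eqref{keq} and Lemma \ref{errorlem}(a) give
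$$|\Delta\hat h|\leq C(\lambda^{-2}+\rho^2w^{-4}),\qquad\int_{V_i}|\Delta\hat h|\leq C\rho=Cr^3\lambda^{-2}.$$
On a ball of radius a large multiple of $\lambda$, write $\hat h$ as a harmonic function plus the Green's potential of $\Delta\hat h$. Both are bounded. The sources within distance $\delta\lambda$ of a point contribute at most $C\rho/w+C\delta^2$ to the potential at that point. For fixed $\delta$, the contribution of the remaining sources is equicontinuous at scale $\lambda$. By the Arzel\`a--Ascoli theorem there is a bounded continuous function $h_\infty$ on $\R^3$ such that, on compact sets,
\begin{equation}\label{Mconv}
|\hat h-h_\infty|\leq C\rho/w+o(1).
\end{equation}
So the limit $b$ at a port is the value of $h_\infty$. By \eqref{mass}, \eqref{effective} and Lemma \ref{errorlem}(c),
$$\int_{V_i}\Delta\hat h=\rho\big(\kappa_i'\,h_\infty(p_i)+o(1)\big).$$
This holds uniformly for the cells in a compact subset of $\R^3$, since Steps 1 and 2 apply to any sequence of them.

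After rescaling, this mass is divided by $\lambda$, and the volume of $V_i$ becomes comparable to $r^3/\lambda^3=\rho/\lambda$. Taking weak limits, we find that $\Delta h_\infty=Vh_\infty$ for a bounded measurable function $V\geq V_0>0$. Testing with $\psi^2h_\infty$, where $\psi=e^{-\delta|x|}$, gives
$$V_0\int\psi^2h_\infty^2\leq\int|\nabla\psi|^2h_\infty^2=\delta^2\int\psi^2h_\infty^2.$$
Choosing $\delta^2<V_0$, we conclude that $h_\infty=0$.

\emph{Step 4: conclusion.} The base points were arbitrary, so every limit $b$ is zero. Hence every limit $q$ is zero, and so is every harmonic function obtained in Step 1. Now take any sequence of points of $X_\rho$. If $w/\rho$ is bounded along it, then $h\to0$ there by Step 1. If $w/\rho\to\infty$, then $h\to0$ by \eqref{clusterconv} or \eqref{Mconv}.
\end{proof}

\subsection{Exact solutions}

\begin{thm}\label{gluethm}
In either setting, far enough along the sequence, there is a smooth function $f$ on $X_\rho$, with $\|f\|\to0$, for which \eqref{xf} defines a nondegenerate special twisted Legendrian $X_\rho^*$.
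\end{thm}

\begin{proof}
We have the Schauder estimate $|h|_{2,\alpha}\leq C(\sup|h|+|w^2Lh|_{0,\alpha})$. Together with Proposition \ref{key} for $c=0$, it shows that $\|f\|\leq C\|Lf\|'$. As $L$ is self-adjoint, it is invertible.

Next, $\|L^{-1}\theta\|\to0$. Otherwise $c=\|L^{-1}\theta\|^{-1}$ is bounded along a subsequence, and $h=c\rho^{-2}L^{-1}\theta$ has $|h|_{2,\alpha}=1$. This contradicts Proposition \ref{key}, Lemma \ref{errorlem}(a) and the Schauder estimate.

Write \eqref{thetaf} as $\theta_f=\theta+Lf+Q(f)$. We have $\II=O(w^{-1})$ and $\nabla f=O(\|f\|\rho^2w^{-1})$. So, for small $\|f\|$, the tensors $B_v$, $v\otimes v$ and $\nabla v$ are $O(\|f\|\rho^2w^{-2})$, while $\nabla v-\nabla^2f=O(\|f\|^2\rho^4w^{-4})$. It follows that
$$\|Q(f_1)-Q(f_2)\|'\leq C(\|f_1\|+\|f_2\|)\|f_1-f_2\|.$$
Thus $f\mapsto-L^{-1}(\theta+Q(f))$ is a contraction of the ball of radius $2\|L^{-1}\theta\|$. Its fixed point is smooth by elliptic regularity. By Lemma \ref{graphlem}, the operator of $X_\rho^*$ is $L+\d Q_f$. This is invertible, since $\d Q_f$ has norm $o(1)$.
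\end{proof}

In Setting I, $X_\rho^*$ converges smoothly to $Z$ away from the nodes. We need two more facts about this setting. The first describes the effect of regluing along the waists.

Let $X$ be a nondegenerate component of $Z$. Call $s\in\R^{\mathcal E}$ \emph{balanced} if $\sum s_e\ell_e=0$ on $\J(Z)$. For such $s$, let $u_s$ be the solution on $X$ of
\begin{equation}\label{us}
L_0u_s=\sum s_e(\delta_{x_e^+}-\delta_{x_e^-})\big|_X.
\end{equation}

\begin{prop}\label{jacobi}
In Setting I, apply Lemma \ref{reglue} to the waists of $X_\rho^*$. For each balanced $s$ there is a direction $\sigma$ whose derivative $h$ satisfies $\rho^{-1}h\to u_s$, smoothly away from the nodes of $X$.
\end{prop}

\begin{proof}
Choose the upper sides. As $\mu\neq0$ at each crossing, we can pick $\sigma_e$ so that the jump $\sigma_e\mu$ converges to $j_e=-s_e/\kappa_e$. Subtract from $h$ a bounded function with the same jumps, supported where $w\leq C\rho$. The uniform bound on $(L+\d Q_f)^{-1}$ then shows that $h$ is bounded, with its rescaled derivatives.

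Off the waists we have $Lh=-\d Q_fh$. So Steps 1 and 2 of Proposition \ref{key} apply with $c=0$. The only change is that the limit on the neck jumps by $j_e$, so that the mass in \eqref{mass} is $\pm\kappa_e(\ell_e(q)-j_e)$. Since $s$ is balanced, we still get $\sum\kappa_e\ell_e(q)\ell_e(q')=0$ for all $q'$. Hence $q=0$, and the masses are $\pm s_e$.

Thus the measures $\rho^{-1}L_0\hat h$ on $X$ are bounded and converge weakly to the right side of \eqref{us}. As $X$ is nondegenerate, $\rho^{-1}\hat h\to u_s$ in $L^1$. Interior elliptic estimates give smooth convergence.
\end{proof}

\begin{prop}\label{plainneck}
In Setting I, let $e\in\mathcal E$ be clean. There is a fixed neighbourhood of its image in $\Sph^7/G$ over which all points of $X_\rho^*$ are plain, for small $\rho$.
\end{prop}

\begin{proof}
The image point has trivial stabilizer, and only points near the neck map close to its orbit. Since $\mu\neq0$, the slice $\{u=0\}$ is transverse to $K$ and gives a chart on $\Sph^7/G$. In this chart the quotient map has the form $(\zeta,u)\mapsto\zeta+u\,b(\zeta,u)$, with $b$ smooth. On $X_\rho^*$ near the neck, $|\zeta|$ is comparable to $w$, while $u=O(w^2)$ and $\d u=O(w)$.

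Suppose the claim fails. Then there are points with $w\to0$ at which the map to $\Sph^7/G$ is not an immersion, or pairs of distinct points with $w\to0$ and the same image. The two points of such a pair have comparable weights. Rescale by $w^{-1}$. Near these points the map converges in $C^1$ to the inclusion of a Lawlor neck, or of $(\Pi^+\cup\Pi^-)\setminus\{0\}$. Both are embeddings, so we have a contradiction.
\end{proof}

\section{Embedded examples}\label{embedded}

Setting II provides a special twisted Legendrian with $M$ as a summand. In this section we remove its self-intersections and then untwist it.

\begin{dfn}
Let $\mathcal B_k\subseteq\F^k$ be the closed semialgebraic sets defined as follows.
\begin{itemize}
\item[$\mathcal B_1$:] $p$ has non-trivial stabilizer, or $Kp\in\Pi$.
\item[$\mathcal B_2$:] For some $g\in G$ we have $p'=gp$ and $\Pi'+g\Pi+\R Kp'\neq T_{p'}\Sph^7$.
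\item[$\mathcal B_3$:] The three points lie in one $G$-orbit.
\end{itemize}
Their codimensions are at least 4, 7 and 12, and so exceed $3k$. A \emph{$k$-defect} of a special twisted Legendrian is a $k$-tuple of distinct points whose tangent planes, on any sheets, give a point of $\mathcal B_k$.
\end{dfn}

The points of a defect are not plain. The 1-defects form a compact set. If there are none, then $X$ immerses in the smooth part of $\Sph^7/G$, so the 2-defects and 3-defects stay away from the diagonals and also form compact sets. If there are no defects at all, the only non-plain points are the nodes of finitely many clean crossings.

By the \emph{jet} of a function at a point we mean its value, gradient and trace-free Hessian. These nine numbers determine the 2-jet of a solution of $Lh=0$. In a chart, $\F$ is the set of 2-jets of graphs with $\Theta=0$. So, for a family of special Legendrians, the map sending a parameter and a point to the tangent plane is a submersion to $\F$ wherever the jets of the variations span. The same holds for $k$-tuples of points and $\F^k$.

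\begin{lem}\label{runge}
Let $X$ be a base and let $z_1,\ldots,z_k\in X$ be distinct non-plain points. Consider the functions $u_s$ of \eqref{us}, for all scaffolds over $X$ with clean crossings and all balanced $s$. Their jets at $z_1,\ldots,z_k$ span $\R^{9k}$.
\end{lem}

\begin{proof}
The nodes of a clean crossing which lie on $X$ are plain points of $X$, so each $u_s$ is smooth near the $z_j$. Suppose a non-zero functional $T$ of the jets annihilates all $u_s$. View $T$ as a distribution and let $v=L^{-1}T$, which is smooth off the $z_j$. Extending $v$ by zero on the spheres, we have $T(u_s)=\sum s_e\ell_e(v)$.

We claim that $v$ is unbounded near some $z_j$. If not, its restriction to the complement of the $z_j$ extends to a smooth solution of $Lv=0$. Then $T=LT'$, with $T'\neq0$ supported at the $z_j$. So at some $z_j$ the top order part of $T$ is divisible by the Laplacian. This is impossible, since $T$ has order at most 2 and its second order part is trace-free.

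Suppose $v$ is unbounded near $z_1$. Apply Corollary \ref{portcor} to a tangent plane of $X$ at $z_1$. Take points $y\to z_1$ with $|v(y)|\to\infty$ and $\mu(y)\neq0$, and move $S$ slightly so that it passes through the image of $y$. This creates a crossing with upper node $y$, which we add to the scaffold. There are balanced vectors $s$, bounded as $y\to z_1$, with coefficient 1 at this crossing. The other nodes on $X$ stay away from the $z_j$. Hence $\sum s_e\ell_e(v)\neq0$ for suitable $y$.

This remains true when we perturb the spheres to make all crossings clean, because the space of balanced vectors varies continuously. We have a contradiction.
\end{proof}

\begin{prop}\label{nodefects}
From any base $X$, by gluing scaffolds as in Setting I and regluing along the waists, we can obtain a base with no defects.
\end{prop}

\begin{proof}
We perform the following construction twice. In the first round, $\mathcal D$ is the set of 1-defects. In the second there are no 1-defects, and $\mathcal D$ is the set of 2-defects and 3-defects. In both rounds $\mathcal D$ is compact.

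By Lemma \ref{runge} and compactness, finitely many functions $u_s$ have spanning jets at every tuple in $\mathcal D$. Let $Z$ be the union of their scaffolds, with each $s$ extended by zero. Perturb the spheres using Lemma \ref{genericlem}. Then the crossings are clean, $Z$ has the same defects as $X$, and the jets still span on a compact neighbourhood $\mathcal N$ of $\mathcal D$ which avoids the nodes.

Weight $Z$ as a cluster and let $X_\rho^*$ be given by Theorem \ref{gluethm}. It is connected, nondegenerate and has a plain point, so it is simple by Lemma \ref{simplelem}(b). After a small move of $S_*$, its crossings with $X$ avoid the nodes, and so persist. Thus $X_\rho^*$ is a base for small $\rho$.

By Proposition \ref{plainneck} and smooth convergence away from the nodes, all defects of $X_\rho^*$ of the kind under consideration lie in the interior of $\mathcal N$, for small $\rho$. For the same reason no 1-defects appear in the second round. By Proposition \ref{jacobi}, the variations of the family $X_\rho^*(\sigma)$ have spanning jets on $\mathcal N$.

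Fix such a $\rho$. For small $\sigma$, the relevant defects of $X_\rho^*(\sigma)$ still lie in $\mathcal N$, and the map taking $\sigma$ and a $k$-tuple in $\mathcal N$ to $\F^k$ is a submersion. Since $\mathcal B_k$ has codimension greater than $3k$, its preimage has smaller dimension than the space of $\sigma$. So for almost every small $\sigma$, the base $X_\rho^*(\sigma)$ has none of these defects.
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{gluethm} in Setting II gives a connected nondegenerate special twisted Legendrian $X_1$, built from $M$, spheres and anchors.

We first turn it into a base. Choose a point of $X_1$ where $\mu\neq0$; there are such points on the anchors. By Corollary \ref{portcor}, there is a scaffold over a new copy of the anchor, containing a sphere $S$ which crosses $X_1$ at this point. Together with $X_1$ and this crossing, it can be weighted to form a cluster. After a generic perturbation of the spheres, $S$ is transverse to $X_1$ and contains a plain point of the cluster. Gluing in Setting I gives a connected nondegenerate $X_2$ with a plain point. It is a base, by Lemma \ref{simplelem}(b) and the persistence of the crossings of $S_*$ with the anchor.

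By Proposition \ref{nodefects} we obtain a nondegenerate $X_3$ without defects. Its non-plain points are the nodes of finitely many clean crossings. Since $\J(X_3)=0$, these crossings form a cluster for any choice of weights. Glue at all of them. By Proposition \ref{plainneck} and smooth convergence elsewhere, every point of the result $X_4$ is plain when $\rho$ is small. In other words, $\iota:P\to\Sph^7$ is an embedding. Moreover, $X_4$ is nondegenerate.

The waists from all stages may be isotoped to be disjoint. They cut $X_4$ into one punctured copy of $M$, with the trivial flat bundle, and punctured copies of $\Sph^3/\{\pm1\}$ and $\Sph^3/Q_8$, with their standard flat bundles. With respect to the standard sheets, the bundles are joined at each waist by an element of $G$. The finite groups $G_n=\Z_n\cdot T_m\cdot Q_8$, where $\Z_n\subseteq\U(1)$, become dense in $G$ as $n\to\infty$. So by Lemma \ref{reglue} we can move all these elements into one $G_n$, by a deformation so small that $\iota$ remains an embedding.

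The holonomy is now finite. Hence a leaf $A\subseteq P$ is compact and connected, and $\iota$ embeds it in $\Sph^7$ as a special Legendrian submanifold. The preimages of the waists cut $A$ into $d\geq1$ punctured copies of $M$, each with its given orientation, and finitely many punctured 3-spheres. As $A$ is oriented, it is the connected sum of $d$ copies of $M$ and some number of copies of $\Sph^1\times\Sph^2$.
\end{proof}

\end{document}
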